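\documentclass[11pt]{amsart}

\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{ex}{Example}[section]
\newtheorem*{question*}{Question}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}{Conjecture}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Exc}{Exc}

\def\A{\mathbb{A}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\P{\mathbb{P}}
\def\Z{\mathbb{Z}}
\def\cO{\mathcal{O}}
\def\cM{\mathcal{M}}
\def\cT{\mathcal{T}}
\def\Qbar{\bar{\Q}}
\def\eps{\varepsilon}
\def\abar{\overline{\alpha}}

\begin{document}

\title[Dynamical degrees attained at no algebraic point]
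{Birational Maps Whose Dynamical Degree Is Attained at No Algebraic Point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct birational selfmaps of $\P^N$ over $\Q$, for all $N\ge 8$, such that the upper arithmetic degree of every algebraic point is strictly smaller than the dynamical degree. This answers a question of Matsuzawa and Xie. The dynamical degree of each of these maps is an integer, while its arithmetic degrees include infinitely many algebraically independent numbers. We also determine exactly which sets occur as the locus where the dynamical degree drops in a family defined over $\Q$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\varphi:\P^N\dashrightarrow\P^N$ be a dominant rational map. Its {\em dynamical degree} is the birational invariant
\[
\delta(\varphi):=\lim_{n\to\infty}\deg(\varphi^n)^{1/n}.
\]
Assume that $\varphi$ is defined over $\Qbar$, and write $\P^N_\varphi(\Qbar)$ for the set of algebraic points whose forward orbit avoids the indeterminacy locus. If $h$ is the Weil height, the {\em upper arithmetic degree} of such a point $P$ is
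\[
\abar_\varphi(P):=\limsup_{n\to\infty}\max\{1,h(\varphi^n(P))\}^{1/n}.
\]
When this is a limit, it is called the {\em arithmetic degree} and is denoted by $\alpha_\varphi(P)$. One always has $\abar_\varphi(P)\le\delta(\varphi)$.

How much of the geometry of $\varphi$ can be read from heights? Work on this problem has been guided by the following conjecture of Kawaguchi and Silverman \cite{KS,Sil}, which they stated for general projective varieties.

\begin{conj}
\label{conj:KS}
For $\varphi$ as above:
\begin{enumerate}
\item every point of $\P^N_\varphi(\Qbar)$ has an arithmetic degree;
\item all arithmetic degrees are algebraic integers;
\item $\varphi$ has only finitely many arithmetic degrees;
\item a point with Zariski dense orbit has arithmetic degree $\delta(\varphi)$.
\end{enumerate}
\end{conj}

Monomial maps are the model case. By theorems of Silverman \cite{Sil} on the torus and of Lin \cite{Lin} on toric varieties, their arithmetic degrees form an explicit finite set of algebraic integers, and the largest element of this set is $\delta(\varphi)$. For general maps, part (3) was disproved by Lesieutre and Satriano \cite{LS}. Part (2) was disproved by Matsuzawa and Wang \cite{MW}, building on the transcendental dynamical degrees of \cite{BDJ,BDJK}. The remaining feature of the model case, that $\delta(\varphi)$ is itself an arithmetic degree, has held in every case examined. Unlike part (4), it also says something about maps without dense orbits.

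\begin{question*}[{Matsuzawa--Xie \cite[Question 3.4]{MX}}]
Does every dominant rational selfmap $\varphi$ over $\Qbar$ have an algebraic point $P$ with $\alpha_\varphi(P)=\delta(\varphi)$?
\end{question*}

Kawaguchi and Silverman \cite{KSex} found such points for several classes of maps. They exist for all surjective endomorphisms of projective varieties (see \cite[Theorem 1.6]{MSS} and \cite{SaSh}) and for $1$-cohomologically hyperbolic maps \cite{MW}. For an arbitrary map and any $\eps>0$, Matsuzawa and Xie \cite{MX} proved that the points with $\alpha_\varphi(P)\ge\delta(\varphi)-\eps$ are Zariski dense. Our main result is that $\eps$ cannot be removed.

\begin{thmA}
For every $N\ge 8$ there is a birational map $\Phi:\P^N\dashrightarrow\P^N$, defined over $\Q$, such that $\delta(\Phi)$ is an integer and
\[
\abar_\Phi(P)<\delta(\Phi)\qquad\text{for all }P\in\P^N_\Phi(\Qbar).
\]
\end{thmA}

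In particular, $h(\Phi^n(P))/\delta(\Phi)^n\to 0$ for every such $P$, although $\delta(\Phi)>1$. The map $\Phi$ preserves a nonconstant rational function, so it has no dense orbit. Our results do not decide parts (1) and (4) of Conjecture~\ref{conj:KS}. Parts (2) and (3), however, fail for $\Phi$ in a strong sense: no finitely generated field contains all of its arithmetic degrees.

\begin{thmB}
The map $\Phi$ in Theorem A can be chosen so that the arithmetic degrees of its $\Q$-rational points include infinitely many algebraically independent numbers, and so that the $\Q$-rational points with transcendental arithmetic degree are Zariski dense.
\end{thmB}

Matsuzawa and Xie observed that their question would have a negative answer if there were a family of maps whose dynamical degree drops at {\em every} algebraic parameter, and they left the existence of such a family open. For the Picard number of a smooth proper family this cannot happen \cite{And,MP}. On the other hand, Xie \cite{Xie1} found a birational map of $\P^2$ over $\Q$ whose dynamical degree drops modulo every prime. We construct the required family, and in fact we find all sets on which a drop can occur.

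Let $(\psi_z)_{z\in T}$ be a family of dominant rational selfmaps of $\P^N$ over an irreducible quasiprojective variety $T$ with generic point $\eta$, all defined over $\Q$. Following Silverman and Call \cite{SC}, but allowing complex parameters, we consider the {\em exceptional set}
\[
\Exc(\psi):=\{z\in T(\C)\ |\ \delta(\psi_z)<\delta(\psi_\eta)\}.
\]
Silverman and Call asked when such sets have bounded height and how two of them can intersect. Their paper contains an example, due to Xie, in which the exceptional set is the set of positive integers. Xie later proved that $z\mapsto\delta(\psi_z)$ is lower semicontinuous and that dynamical degrees can be computed to any precision \cite{Xie2}. The second fact restricts $\Exc(\psi)$, and we show that there is no other restriction. Call a subset of $T(\C)$ {\em enumerable} if it equals $\bigcup_n Z_n(\C)$ for a computable sequence of proper, possibly empty, closed subsets $Z_n\subset T$ defined over $\Q$.

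\begin{thmC}
Let $T$ be an irreducible quasiprojective variety over $\Q$. A set $\Sigma\subset T(\C)$ is the exceptional set of a family defined over $\Q$ if and only if it is enumerable. In that case the family can be chosen to consist of birational selfmaps of $\P^9$, with $\delta(\psi_z)$ equal to a fixed integer for $z\notin\Sigma$ and transcendental for $z\in\Sigma$.
\end{thmC}

All three theorems come from one construction. To a program with two counters we attach a birational map. Along an orbit over a global field, a certain coordinate $t$ acquires new zeros at each step. At each of these places the map starts a fresh copy of the program, storing the counters as orders of vanishing. The program evaluates a list of polynomials at a parameter $s$. Whenever it finds the value zero, another coordinate gains a smaller pole than usual. Summing over all places gives an exact formula for the dynamical degree (Theorem~\ref{thm:formula}). For Theorem A, the program lists all nonzero integer polynomials.

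Several ingredients have precedents. The simulation of machines by real dynamical systems is classical \cite{Moo,SiSo}, and Bell \cite{Bell} has used computability theory to study return sets of subvarieties. Computing degrees by counting special values along a curve is the method of Halburd \cite{Hal}. Convolution equations for degrees, and the resulting power series equations for $\delta$, are central to \cite{BDJ,BDJK}, where the coefficients come from powers of an integer matrix.

Section~\ref{section:construction} contains the construction and the analysis of an orbit at one place. In Section~\ref{section:growth} we compute height and degree growth and prove Theorems A and B. Theorem C is proved in Section~\ref{section:families}.

\section{Heights, Counter Machines and Birational Maps}
\label{section:construction}

All fields in this paper have characteristic zero.

\subsection{Heights and degrees}
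By a {\em global field} $K$ we mean a number field, or the function field of a curve over an algebraically closed field. Its places $v$ have absolute values $|\cdot|_v$ and weights $n_v>0$ satisfying the product formula, and
\[
h([x_0:\cdots:x_N])=\sum_v n_v\log\max_i|x_i|_v.
\]
We identify $\A^N$ with the chart $x_0=1$ and write $v(a)=-\log|a|_v$. For $a\in K^*$,
\begin{equation}
\label{eq:product}
h(a)=\sum_v n_v\max\{0,-v(a)\}=\sum_v n_v\max\{0,v(a)\},
\end{equation}
and $|h(a-1)-h(a)|\le\log 2$. Arithmetic degrees of $K$-points are defined as in the introduction.

We need two known facts. The first is due to Silverman \cite{Sil}, and the second is a special case of the product formula for dynamical degrees \cite{DN}. We include the short proofs.

\begin{lem}
\label{lem:upper}
If $\varphi$ is a dominant rational selfmap of $\P^N$ over a global field $K$, then $\abar_\varphi(P)\le\delta(\varphi)$ for all $P\in\P^N_\varphi(K)$.
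\end{lem}

\begin{proof}
Fix $l\ge1$. The map $\varphi^l$ is regular along the orbit of $P$, so
\[
h(\varphi^{n+l}(P))\le\deg(\varphi^l)\,h(\varphi^n(P))+C_l
\]
for all $n$. Hence $\abar_\varphi(P)\le\deg(\varphi^l)^{1/l}$. Let $l\to\infty$.
\end{proof}

\begin{lem}
\label{lem:total}
Let $\varphi$ be a dominant rational selfmap of $\A^N$ over a rational function field $K(s_1,\dots,s_m)$. Then the selfmap $\Phi(s,x)=(s,\varphi(x))$ of $\A^{m+N}$ over $K$ satisfies $\delta(\Phi)=\delta(\varphi)$.
\end{lem}

\begin{proof}
Clearly $\deg(\varphi^n)\le\deg(\Phi^n)$. Conversely, represent $\varphi^l$ by forms of degree $d=\deg(\varphi^l)$ whose coefficients are polynomials in $s$ of degree at most $C$. Their $n$-fold composite has degree $d^n$, and its coefficients have degree at most $Cnd^n$. Thus $\deg(\Phi^{ln})\le(Cn+1)d^n+1$, and $\delta(\Phi)\le\deg(\varphi^l)^{1/l}$ for every $l$.
\end{proof}

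\subsection{Counter machines}
Fix $m,e\ge1$ and put $R=\Z[s_1,\dots,s_m]$. Our machines have two counters, which control the computation, and $e$ registers holding elements of $R$. A {\em machine} consists of a set of states $I=\{0,\dots,k-1\}$, with $k\ge2$, and the following data:
\begin{itemize}
\item a transition function $\tau:I\times\{0,1\}^2\to I$;
\item increments $\iota_1,\iota_2:I\to\{-1,0,1\}$;
\item for each $i\in I$, an affine operation $r\mapsto U_ir+V_i$, where the entries of $U_i\in\Mat_e(R)$ and $V_i\in R^e$ have degree at most one;
\item a function $\chi:I\to\{0,1\}$ with $\chi(0)=0$.
\end{itemize}
Its {\em run} is the sequence $(i_j,\nu_{1,j},\nu_{2,j},\rho_j)\in I\times\Z\times\Z\times R^e$, $j\ge0$, which starts at $(0,0,0,0)$ and obeys
\begin{gather*}
i_{j+1}=\tau\bigl(i_j,[\nu_{1,j}=0],[\nu_{2,j}=0]\bigr),\\
\nu_{l,j+1}=\nu_{l,j}+\iota_l(i_j),\qquad
\rho_{j+1}=U_{i_j}\rho_j+V_{i_j}.
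\end{gather*}
Here $[\nu=0]$ is $1$ if $\nu=0$ and is $0$ otherwise. We require the counters to stay nonnegative during the run, so that $0\le\nu_{l,j}\le j$.

We call $j$ a {\em test time} if $\chi(i_j)=1$. The {\em output} $\omega_j\in R$ is the first entry of $\rho_j$ if $j$ is a test time, and is $1$ otherwise. For an $m$-tuple $s$ of elements of a field, set
\[
J(s):=\{j\ge0\ |\ \omega_j(s)=0\}.
\]
Note that $0\notin J(s)$.

\begin{lem}
\label{lem:program}
Assume that $m=e=1$ or that $e=2$. For every computable sequence $g_1,g_2,\dots$ in $R$, there is a machine with infinitely many test times $j_1<j_2<\cdots$ such that
\[
\omega_{j_n}=g_n\quad\text{and}\quad j_{n+1}\ge 2^{j_n}\qquad\text{for all }n\ge1.
\]
\end{lem}

\begin{proof}
If $m=e=1$, let $\Omega$ be the set of operations sending $r$ to $0$, $s_1r$, or $r\pm1$. If $e=2$, let $\Omega$ be the set of operations sending $(r_1,r_2)$ to
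\[
(0,r_2),\qquad (r_1,1),\qquad (r_1,s_ir_2),\qquad\text{or}\qquad(r_1\pm r_2,r_2).
\]
From $g\in R$ one can compute a word in $\Omega$ which leaves $g$ in the first register, whatever the previous contents were. In the first case use Horner's rule. In the second, build the monomials of $g$ in $r_2$ and accumulate them in $r_1$.

Consider a Turing machine $\cT$ which starts on a blank tape and, on entering certain states, announces a letter of $\Omega\cup\{\mathsf{test}\}$. By Minsky's theorem \cite[Chapters 11 and 14]{Min}, one can effectively convert $\cT$ into a program with two counters, initially zero, which simulates it step by step. Each instruction of this program increments a counter, decrements a positive counter, or branches according to whether a counter is zero. The state of $\cT$ is kept in the finite control, so we can insert instructions which announce the same letters in the same order.

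Regard the instructions as states, and add an idle initial state. A state announcing a letter of $\Omega$ performs that operation, and all other states leave the registers unchanged. Let $\chi=1$ exactly at the states announcing $\mathsf{test}$. This gives a machine $\cM(\cT)$ in our sense, depending computably on $\cT$.

By Kleene's recursion theorem \cite[\S11.2]{Rog}, a Turing machine may use its own description. We may therefore define $\cT$ to do the following for $n=1,2,\dots$. It announces the word for $g_n$, followed by $\mathsf{test}$. It then silently computes the run of $\cM(\cT)$ up to the $n$-th test time $j_n$. This computation ends, because $\cT$ has already announced $\mathsf{test}$ $n$ times. Finally it announces $2^{j_n}$ copies of a fixed letter of $\Omega$. Each announcement takes $\cM(\cT)$ at least one step, so $\cM(\cT)$ has the required properties.
\end{proof}

\subsection{The birational map attached to a machine}
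Fix a machine with $k$ states, and put
\[
L=2k+3,\qquad M=3L+2,\qquad D=2M-1.
\]
We use coordinates $x=(u,t,p,q,c_1,c_2,r)$ on $\A^{e+6}$, where $r=(r_1,\dots,r_e)$. The coordinates $q$, $c_l$ and $r$ will represent the state, the counters and the registers. The coordinate $p$ is there only to make the map invertible.

For $i\in I$, let $\lambda_i\in\Z[1/k!][q]$ be the Lagrange polynomial of degree $k-1$ which is $1$ at $i$ and $0$ at the other elements of $I$. Write $c^{[1]}=c$ and $c^{[0]}=1-c$, and define
\begin{align*}
H&=q^{M-k}\prod_{i\in I}(q-i)
 +\sum_{i\in I}\ \sum_{z_1,z_2\in\{0,1\}}\tau(i,z_1,z_2)\,\lambda_i(q)\,c_1^{[z_1]}c_2^{[z_2]},\\
\mu_l&=\sum_{i\in I}\lambda_i(q)^3\,t^{\iota_l(i)},\qquad
U=\sum_{i\in I}\lambda_i(q)U_i,\qquad V=\sum_{i\in I}\lambda_i(q)V_i,\\
\omega&=1+(r_1-1)\sum_{i\in I}\chi(i)\lambda_i(q),\qquad
E=q^L+\frac1t+\frac{\omega^2}{t^2}.
\end{align*}
For a field $K$ and $s\in K^m$, the map $\varphi_s:x\mapsto x'$ is given by
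\begin{equation}
\label{eq:map}
\begin{aligned}
u'&=uE, &\qquad q'&=y\,(H+tp)+y^2(y-1),\\
t'&=yt, & c_l'&=y\,\mu_lc_l+1-y\quad(l=1,2),\\
p'&=q, & r'&=y\,(Ur+tr+V),
\end{aligned}
\qquad\text{where } y=1-\frac1{u'}.
\end{equation}
The parameter $s$ enters only through $U$ and $V$.

\begin{lem}
For every $s$, the map $\varphi_s$ is birational.
\end{lem}

\begin{proof}
We recover $x$ rationally from $x'$. First $u'$ gives $y$, and then $t=t'/y$ and $q=p'$. The functions $\mu_l$ and $\det(U+t\,\mathrm{Id})$ depend only on $q$ and $t$. They are nonzero, since $\mu_l=t^{\iota_l(0)}$ at $q=0$ and the determinant is monic in $t$. So we recover $c_l$ from $c_l'$ and $r$ from $r'$. Finally $q'$ gives $p$, and $u=u'/E$.
\end{proof}

We regard $\varphi_s$ as a selfmap of $\P^{e+6}$. If $ut\ne0$ and $u'\notin\{0,1\}$ at a point $x\in\A^{e+6}$, then $\varphi_s$ is regular at $x$, and again $u't'\neq0$.

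\subsection{Orbits at a single place}
Let $K$ be a global field and let $s\in K^m$. Put $\eps_j=1$ for $j\in J(s)$ and $\eps_j=2$ for all other $j\ge0$, and define
\begin{equation}
\label{eq:ab}
a_j=\sum_{0\le i<j}\eps_i,\qquad b_j=-1+(M-2)\sum_{0\le i<j}M^i.
\end{equation}
Fix a place $v$. We call it {\em good} if it is non-archimedean, the coordinates of $s$ lie in its valuation ring $\cO$, and $k!$ and all the nonzero values $\omega_j(s)$ are units of $\cO$.

Let $x\in K^{e+6}$ satisfy $ut\neq0$. We distinguish three kinds of behavior at $v$.
\begin{itemize}
\item $x$ is {\em quiet} if $v$ is good, all coordinates of $x$ lie in $\cO$, and $t$ is a unit.
\item $x$ is {\em running}, with {\em age} $j\ge0$ and {\em weight} $w>0$, if $v$ is good and
\begin{gather*}
v(t)=w,\qquad v(u)=-a_jw,\qquad p\in\cO,\qquad q\in i_j+t\cO,\\
c_l\in t^{\nu_{l,j}}(1+t\cO),\qquad r\in\rho_j(s)+t\cO^e.
\end{gather*}
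\item $x$ is {\em escaping} if $|q|_v>C_v$ and each of $u^{-1},t,t^{-1},p,c_l,r_i$ has absolute value at most $|q|_v$.
\end{itemize}
The constant $C_v$ is fixed by the next lemma.

\begin{lem}
\label{lem:escaping}
There is a constant $C_v\ge1$, equal to $1$ if $v$ is good and at least $2$ if $v$ is archimedean, with the following property. If $x$ is escaping, then
\[
|u'|_v\ge\max\{|u|_v,|q|_v\},\qquad |u'-1|_v>1,
\]
and $x'$ is escaping. Moreover, $|u'|_v=|u|_v|q|_v^L$ and $|q'|_v=|q|_v^M$. These equalities are exact if $v$ is non-archimedean, and hold up to factors in $[\frac12,2]$ otherwise.
\end{lem}

\begin{proof}
Regard the expressions in \eqref{eq:map} as polynomials in $t,t^{-1},p,q,c_l,r_i$, where each of these has degree one. Then
\begin{gather*}
\deg(E-q^L)\le 2k+2=L-1,\qquad \deg(H+tp-q^M)\le M-1,\\
\deg(\mu_lc_l)\le 3k-1,\qquad \deg(Ur+tr+V)\le k.
\end{gather*}
Put $Q=|q|_v$. At an escaping point, a fixed polynomial of degree $d$ is $O(Q^d)$. Hence $u'=uq^L(1+O(Q^{-1}))$, where $|uq^L|_v\ge Q^{L-1}$. For large $Q$ it follows that $y=1+O(Q^{-1})$ and $q'=q^M(1+O(Q^{-1}))$. It also follows that $1/u',t',1/t',p',c_l',r_i'$ are all $O(Q^{3k-1})$. Since $3k-1<M$, all the assertions hold when $C_v$ is large enough. If $v$ is good, the coefficients of our polynomials lie in $\cO$. The estimates then hold for all $Q>1$, with implied constants equal to $1$.
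\end{proof}

The next lemma says that $\varphi_s$ carries out one step of the machine.

\begin{lem}
\label{lem:running}
If $x$ is running with age $j$ and weight $w$, then $|u'|_v>|u|_v\ge1$, and $x'$ is running with age $j+1$ and weight $w$.
\end{lem}

\begin{proof}
All congruences are modulo $t\cO$. We have $\lambda_{i_j}(q)\equiv1$ and $\lambda_i(q)\equiv0$ for $i\ne i_j$. Therefore $\omega\equiv\omega_j(s)$. If $j\notin J(s)$, then $\omega$ is a unit and $v(E)=-2w$. If $j\in J(s)$, then $\omega^2/t^2\in\cO$ and $v(E)=-w$. In both cases $v(u')=-a_{j+1}w$. Since $\eps_0=2$, we have $a_{j+1}\ge j+2$, and so
\begin{equation}
\label{eq:y}
1-y\in t^{j+2}\cO.
\end{equation}
In particular $t'\in t(1+t\cO)$. We may thus check the remaining conditions with $t$ in place of $t'$.

As $\nu_{l,j}\ge0$, we have $c_l\equiv[\nu_{l,j}=0]$. It follows that $q'\equiv H\equiv i_{j+1}$. Similarly $r'\equiv\rho_{j+1}(s)$, and $p'=q\in\cO$.

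In the sum defining $\mu_l$, the terms with $i\neq i_j$ lie in $t^2\cO$. Since $\iota_l(i_j)\le1$, this gives $\mu_l\in t^{\iota_l(i_j)}(1+t\cO)$, and hence
\[
y\,\mu_lc_l\in t^{\nu_{l,j+1}}(1+t\cO).
\]
By \eqref{eq:y} and the bound $\nu_{l,j+1}\le j+1$, adding $1-y$ preserves this set. So it contains $c_l'$.
\end{proof}

It remains to see what can happen to a quiet point.

\begin{lem}
\label{lem:quiet}
Suppose that $x$ is quiet and $u'\notin\{0,1\}$. Then $u'\in\cO$, and exactly one of the following holds.
\begin{enumerate}
\item $u'$ and $u'-1$ are units, and $x'$ is quiet.
\item $w:=v(u'-1)>0$, and $x'$ is running with age $0$ and weight $w$.
\item $w:=v(u')>0$, and $x'$ is escaping.
\end{enumerate}
For all $j\ge0$, the $u$-coordinate of $\varphi_s^j(x')$ has valuation $-a_jw$ in case (2) and $-b_jw$ in case (3).
\end{lem}

\begin{proof}
Since $t$ is a unit, $E$, $H$, $\mu_l$, $U$ and $V$ are integral at $x$. In particular $u'\in\cO$. If $u'$ and $u'-1$ are units, then so is $y$, and $x'$ is quiet.

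If $v(u'-1)=w>0$, then $u'$ is a unit and $v(t')=v(y)=w$. By \eqref{eq:map}, the elements $q'$, $c_l'-1$ and $r_i'$ lie in $y\cO=t'\cO$, and $p'\in\cO$. So $x'$ is running with age $0$, and Lemma~\ref{lem:running} gives the later valuations.

If $v(u')=w>0$, then $v(t')=v(y)=-w$. The term $y^3$ dominates in $q'$, so $v(q')=-3w$. The elements $1/u',1/t',p',c_l',r_i'$ have valuation at least $-w$. So $x'$ is escaping. By Lemma~\ref{lem:escaping}, the $u$-coordinate of $\varphi_s^j(x')$ has valuation $w-3Lw\sum_{i<j}M^i$. This equals $-b_jw$, because $3L=M-2$.
\end{proof}

\section{Height Growth and Degree Growth}
\label{section:growth}

We first study the real numbers which will appear as growth rates. We then add up the local information from Section~\ref{section:construction} and deduce Theorems A and B.

\subsection{The growth rates}
For any set $J$ of nonnegative integers, put $\eps_j=1$ for $j\in J$ and $\eps_j=2$ otherwise, as before. Define
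\[
G_J(X):=\frac{M-2}{X-M}+\sum_{j\ge0}\frac{\eps_j}{X^{j+1}}\qquad(X>M).
\]
This function decreases strictly from $+\infty$ to $0$. Let $\Delta(J)$ be the unique solution of $G_J(X)=1$. Summing the geometric series, we can rewrite this equation as
\begin{equation}
\label{eq:Delta}
\frac{(D-X)(X-2)}{(X-1)(X-M)}=\sum_{j\in J}\frac1{X^{j+1}}.
\end{equation}
Thus $\Delta(\emptyset)=D$. Enlarging $J$ strictly decreases $G_J$, and hence also $\Delta(J)$. Since $G_J(D-1)>1$, we obtain
\begin{equation}
\label{eq:drop}
D-1<\Delta(J)<D\qquad\text{for all }J\ne\emptyset.
\end{equation}

The following lemma is proved by a Liouville-type argument of a classical kind; compare \cite{Dur}.

\begin{lem}
\label{lem:independent}
Let $j_1,j_2,\dots$ be positive integers with $j_{n+1}\ge2^{j_n}$, and put $\theta_i=\Delta(\{j_i,j_{i+1},\dots\})$. Then the numbers $\theta_1<\theta_2<\cdots$ are algebraically independent over $\Q$.
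\end{lem}

\begin{proof}
For $n\ge i$, let $J_{i,n}=\{j_i,\dots,j_n\}$ and $\theta_{i,n}=\Delta(J_{i,n})$. By \eqref{eq:Delta}, $\theta_{i,n}$ is a root of
\[
X^{j_n+1}(X-D)(X-2)+(X-1)(X-M)\sum_{j\in J_{i,n}}X^{j_n-j},
\]
a monic integer polynomial of degree $j_n+3$. Its complex roots are bounded independently of $i$ and $n$. Indeed, as $|X|\to\infty$ the left side of \eqref{eq:Delta} tends to $-1$, while the right side has modulus at most $1/(|X|-1)$.

On $[D-1,D]$, the derivative of $G_J$ lies between two negative constants which do not depend on $J$. Also $G_{J_{i,n}}(\theta_i)-1=\sum_{l>n}\theta_i^{-j_l-1}$. The mean value theorem now gives
\begin{equation}
\label{eq:approx}
\theta_{i,n}-\theta_i\asymp\theta_i^{-j_{n+1}}\qquad(n\to\infty).
\end{equation}

Suppose that $F(\theta_1,\dots,\theta_d)=0$ for a nonzero $F\in\Z[X_1,\dots,X_d]$, chosen of least total degree. Let $i$ be the least index such that $X_i$ occurs in $F$. By minimality, $\partial F/\partial X_i$ does not vanish at $(\theta_1,\dots,\theta_d)$. By \eqref{eq:approx}, we have $\theta_{l,n}-\theta_l=o(\theta_{i,n}-\theta_i)$ for $l>i$. Taylor's formula therefore shows that $\beta_n:=F(\theta_{1,n},\dots,\theta_{d,n})$ satisfies
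\[
|\beta_n|\asymp\theta_i^{-j_{n+1}}.
\]
So for large $n$, the number $\beta_n$ is a nonzero algebraic integer. Its degree is at most $(j_n+3)^d$, and its conjugates are bounded by a constant $C>1$ independent of $n$. Taking the norm gives $|\beta_n|\ge C^{-(j_n+3)^d}$. Hence $j_{n+1}=O(j_n^d)$, which contradicts $j_{n+1}\ge2^{j_n}$.
\end{proof}

\subsection{The growth formula}
Fix a machine, a global field $K$, and $s\in K^m$. A point $x\in K^{e+6}$ with $ut\ne0$ is called {\em admissible} if it is quiet, running or escaping at each place of $K$, and is escaping at one place at least.

\begin{prop}
\label{prop:growth}
If $x$ is admissible, then its orbit under $\varphi_s$ is well-defined, and $\alpha_{\varphi_s}(x)$ exists and equals $\Delta(J(s))$.
\end{prop}

\begin{proof}
Write $x_n=\varphi_s^n(x)$, and let $u_n$ and $q_n$ be its $u$- and $q$-coordinates. Applying Lemma~\ref{lem:escaping} at an escaping place, we see inductively that $u_n\notin\{0,1\}$ for all $n\ge1$. So the orbit is well-defined and is given by \eqref{eq:map}. For $n\ge1$, put
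\[
d_n=h(u_n)>0,\qquad d_n^*=h(u_n-1).
\]
By Lemmas \ref{lem:escaping}--\ref{lem:quiet}, each $x_n$ is admissible, and at each place $v$ its coordinates are bounded by $\max\{1,|u_{n+1}|_v\}$. Hence $d_n\le h(x_n)\le d_{n+1}$. It suffices to prove that $d_n^{1/n}$ tends to $\Delta:=\Delta(J(s))$.

Let $S$ be the set of places where $x$ is not quiet. It is finite, since $|t|_v<1$ or $|q|_v>1$ for $v\in S$. For $v\in S$ and $n\ge1$, both $|u_n|_v$ and $|u_n-1|_v$ exceed $1$. At the running places, $\log|u_n|_v=O(n)$. At the escaping places, Lemma~\ref{lem:escaping} gives $\log|q_n|_v\asymp M^n$, and then $\log|u_n|_v\asymp M^n$. Therefore
\[
f_n:=\sum_{v\in S}n_v\log|u_n|_v\asymp M^n.
\]

Now let $v\notin S$. Either the orbit is quiet at $v$ forever, or there is a first $i\ge1$ such that $x_i$ is not quiet. In the latter situation we say that $v$ {\em starts} at time $i$, and we assign to it the type (2) or (3) and the number $w_v=w$ given by Lemma~\ref{lem:quiet}. As long as $x_n$ is quiet and $n\ge1$, both $u_n$ and $u_n-1$ are units at $v$. After the starting time, both have negative valuation.

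It follows that the places with $v(u_i-1)>0$ are exactly those which start at time $i$ with type (2). Likewise, the places with $v(u_i)>0$ are exactly those which start at time $i$ with type (3). By \eqref{eq:product}, the sum of $n_vw_v$ is $d_i^*$ over the first set and $d_i$ over the second. At a time $n>i$, these places have $v(u_n)=-a_{n-i}w_v$ and $v(u_n)=-b_{n-i}w_v$, respectively. Adding up the poles of $u_n$, we find
\begin{equation}
\label{eq:renewal}
d_n=f_n+\sum_{i=1}^{n-1}\bigl(a_{n-i}\,d_i^*+b_{n-i}\,d_i\bigr).
\end{equation}

Put $\kappa_j=a_j+b_j$. Then $\kappa_0=-1$, and $\kappa_j>0$ for $j\ge1$. Since $|d_i^*-d_i|\le\log2$ and $a_j\le2j$, equation \eqref{eq:renewal} becomes
\begin{equation}
\label{eq:renewal2}
d_n=\tilde f_n+\sum_{j=1}^{n-1}\kappa_j\,d_{n-j},\qquad \tilde f_n=f_n+O(n^2).
\end{equation}
Thus $\tilde f_n=O(M^n)$, and $\tilde f_n>0$ for large $n$. By \eqref{eq:ab}, $\kappa_{j+1}-\kappa_j=\eps_j+(M-2)M^j$. So for $X>M$,
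\[
(1-X^{-1})\Bigl(\sum_{j\ge1}\kappa_jX^{-j}-1\Bigr)=G_J(X)-1.
\]

Suppose that $X>\Delta$. Then $\gamma:=\sum_{j\ge1}\kappa_jX^{-j}<1$. Choose $C>0$ with $\tilde f_n\le CX^n$ for all $n$. Induction using \eqref{eq:renewal2} gives $d_n\le CX^n/(1-\gamma)$.

Suppose that $M<X<\Delta$. Choose $n_0$ such that $\sum_{j=1}^{n_0}\kappa_jX^{-j}\ge1$ and $\tilde f_n>0$ for $n>n_0$. Choose $c>0$ with $d_n\ge cX^n$ for $1\le n\le n_0$. Induction using \eqref{eq:renewal2} gives $d_n\ge cX^n$ for all $n\ge1$.

Letting $X$ tend to $\Delta$ from both sides, we conclude that $d_n^{1/n}\to\Delta$.
\end{proof}

Applying the proposition over a function field computes degrees, and applying it over a number field computes heights.

\begin{thm}
\label{thm:formula}
Let $\varphi_s$ be the maps attached to a machine.
\begin{enumerate}
\item For every field $K_0$ and every $s\in K_0^m$, we have $\delta(\varphi_s)=\Delta(J(s))$.
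\item Let $K$ be a number field and let $s\in K^m$. If the set $\{\omega_j(s)\ |\ j\ge0\}$ is finite, then the admissible points of $K^{e+6}$ are Zariski dense. Each of them has arithmetic degree $\delta(\varphi_s)$.
\end{enumerate}
\end{thm}

\begin{proof}
For (1), consider the birational map
\[
\pi(u,t,p,q,c_1,c_2,r)=(u,\ t,\ p,\ tq,\ 1+tc_1,\ 1+tc_2,\ tr).
\]
Let $\mathbf a$ and $\mathbf b$ be $(e+6)$-tuples of independent variables over $K_0$. Let $K_1$ be an algebraic closure of $K_0(\mathbf a,\mathbf b)$, and let $K=K_1(z)$, with $v$ the order of vanishing and $n_v=1$. All places of $K$ are good, because they are trivial on $K_1$.

The point $x=\pi(\mathbf a+z\mathbf b)$ is admissible. Indeed, at $z=\infty$ its coordinates $u,t,p$ have simple poles and its other coordinates have double poles, so it is escaping. At the zero of $t$ it is running with age $0$ and weight $1$. At every other place it is quiet.

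The generic line $z\mapsto\mathbf a+z\mathbf b$ misses the indeterminacy locus of $\varphi_s^n\circ\pi$, which is defined over $K_0$ and has codimension at least two. Hence $h(\varphi_s^n(x))=\deg(\varphi_s^n\circ\pi)$. Moreover,
\[
\frac{\deg(\varphi_s^n)}{\deg(\pi^{-1})}\le\deg(\varphi_s^n\circ\pi)\le\deg(\varphi_s^n)\deg(\pi).
\]
So (1) follows from Proposition~\ref{prop:growth}.

For (2), the hypothesis implies that all but finitely many places of $K$ are good. Choose an integer $B\ge2$ such that every finite place not dividing $B$ is good. Let $t$ be any power of $B$, and let $u,p,c_l,r_i$ be any integers with $u\ne0$. Put $q=B^n+B^{-n}$. The resulting point is quiet at the finite places not dividing $B$. For all large $n$, it is escaping at the remaining places. These admissible points are Zariski dense. The last assertion follows from (1) and Proposition~\ref{prop:growth}.
\end{proof}

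\subsection{A dynamical degree which is not attained}
From now until the end of this section, let $m=e=1$. Fix a computable enumeration of the nonzero polynomials in $\Z[s]$, and let $g_n$ be the product of the first $n$ of them. Take the machine given by Lemma~\ref{lem:program}, and define $\theta_i$ from its test times as in Lemma~\ref{lem:independent}.

If $s$ is transcendental, then $J(s)=\emptyset$. If $s$ is algebraic, let $i(s)$ be the least $i$ with $g_i(s)=0$. Then $J(s)=\{j_n\ |\ n\ge i(s)\}$, and $\omega_j(s)\in\{0,1\}$ for all large $j$. Theorem~\ref{thm:formula}, Lemma~\ref{lem:independent} and \eqref{eq:drop} now give the family asked about in \cite{MX}.

\begin{cor}
\label{cor:family}
For these birational selfmaps $\varphi_s$ of $\P^7$, the dynamical degree is the integer $D$ when $s$ is transcendental, and is the transcendental number $\theta_{i(s)}<D$ when $s$ is algebraic.\hfill\qed
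\end{cor}

We can now prove the first two theorems of the introduction.

\begin{thmA}
For every $N\ge 8$ there is a birational map $\Phi:\P^N\dashrightarrow\P^N$, defined over $\Q$, such that $\delta(\Phi)$ is an integer and $\abar_\Phi(P)<\delta(\Phi)$ for all $P\in\P^N_\Phi(\Qbar)$.
\end{thmA}

\begin{proof}
On $\A^N=\A^1\times\A^{N-8}\times\A^7$, define
\[
\Phi(s,\zeta,x)=(s,\zeta,\varphi_s(x)).
\]
This map is birational and defined over $\Q$. By Lemma~\ref{lem:total} and Corollary~\ref{cor:family}, $\delta(\Phi)=D$.

We first examine the hyperplane at infinity $H_\infty\subset\P^N$. Along $H_\infty$, the function $u'$ has a pole of order $L+1$, so $y$ restricts to $1$. It follows from \eqref{eq:map} that $q'$ has a pole of order $M>L+1$, and that all the remaining coordinates of $\Phi$ have poles of order at most $3k-1<M$. Hence $\Phi$ sends every point of $H_\infty$ at which it is defined to the point at infinity of the $q$-axis. That point again lies in $H_\infty$. So a well-defined orbit which meets $H_\infty$ is eventually constant, and its arithmetic degree is $1<D$.

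Now let $P\in\P^N_\Phi(\Qbar)$ have its whole orbit in $\A^N$. The coordinates $s$ and $\zeta$ are constant along the orbit, and their values are algebraic. The orbit thus lies in the linear subspace $\Lambda\cong\P^7$ which is the closure of $\{(s,\zeta)\}\times\A^7$. The restriction of $\Phi$ to $\Lambda$ is $\varphi_s$, and it is regular at each point of $\Lambda$ where $\Phi$ is regular. The heights on $\Lambda$ and $\P^7$ agree up to a bounded function. By Lemma~\ref{lem:upper} and Corollary~\ref{cor:family},
\[
\abar_\Phi(P)\le\delta(\varphi_s)<D.\qedhere
\]
\end{proof}

\begin{thmB}
For the map $\Phi$ just constructed, the arithmetic degrees of the $\Q$-rational points include infinitely many algebraically independent numbers, and the $\Q$-rational points with transcendental arithmetic degree are Zariski dense.
\end{thmB}

\begin{proof}
Let $s\in\Q$ and $\zeta\in\Q^{N-8}$. By Theorem~\ref{thm:formula}(2), the admissible points $x\in\Q^7$ are Zariski dense. The denominators in \eqref{eq:map} do not vanish along their orbits. So the $\Phi$-orbit of $(s,\zeta,x)$ is well-defined, and
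\[
\alpha_\Phi(s,\zeta,x)=\alpha_{\varphi_s}(x)=\theta_{i(s)}.
\]
As $s$, $\zeta$ and $x$ vary, these points form a Zariski dense subset of $\P^N$. Each $g_i$ has finitely many roots, so $i(s)$ takes infinitely many values on $\Q$. Both assertions now follow from Lemma~\ref{lem:independent}.
\end{proof}

\begin{remark}
Curves defined over $\Qbar$ need not detect the dynamical degree either. Repeat the construction with $m=e=2$, enumerating the nonzero polynomials in $\Z[s_1,s_2]$. This gives a birational selfmap $\Phi$ of $\P^{10}$ over $\Q$. If $K$ is the function field of a curve over $\Qbar$, any two elements of $K$ are algebraically dependent over $\Q$. The proof of Theorem A then shows that $\abar_\Phi(P)<\delta(\Phi)$ for all $P\in\P^{10}_\Phi(K)$. In particular, there is no line defined over $\Qbar$ whose successive images have degree growth rate $\delta(\Phi)$.
\end{remark}

\section{Exceptional Sets of Families}
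\label{section:families}

Let $T\subset\P^l$ be an irreducible quasiprojective variety over $\Q$. A {\em family} of dominant rational selfmaps of $\P^N$ over $T$ is given, on each member of a finite affine open cover of $T$, by $N+1$ forms of a common degree whose coefficients are regular functions defined over $\Q$. At every point $z$ of $T$, these forms must define a dominant rational map $\psi_z$ which is independent of the chart. A sequence of closed subsets of $T$ is {\em computable} if an algorithm produces defining equations for its $n$-th term.

\subsection{Exceptional sets are enumerable}
This direction is a consequence of two results of Xie.

\begin{thm*}[{Xie \cite[Remark 1.3, Theorems 1.4 and 1.8]{Xie2}}]\
\begin{enumerate}
\item There is an algorithm which, given a presentation of a finitely generated field and a dominant rational selfmap of $\P^N$ over it, computes the dynamical degree to any prescribed precision.
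\item In a family of dominant rational selfmaps, $z\mapsto\delta(\psi_z)$ is lower semicontinuous for the Zariski topology on the scheme $T$.
\end{enumerate}
\end{thm*}

\begin{prop}
\label{prop:necessary}
The exceptional set of a family over $T$ is enumerable.
\end{prop}

\begin{proof}
For a closed subset $Z\subset T$ which is defined and irreducible over $\Q$, let $\delta_Z$ be the dynamical degree at its generic point. By semicontinuity, $\delta(\psi_z)\le\delta_Z$ for all $z\in Z(\C)$. Equality holds if $Z$ is the smallest $\Q$-closed set containing $z$, since degrees are unchanged by field extension. Hence $\Exc(\psi)$ is the union of the sets $Z(\C)$ with $\delta_Z<\delta_T$. All such $Z$ are proper subsets of $T$.

Primality and inclusion of polynomial ideals over $\Q$ are decidable. We can therefore list all irreducible $Z$, together with the corresponding maps over $\Q(Z)$. At stage $n$, compute $\delta_T$ and the first $n$ numbers $\delta_Z$ to within $1/n$. Output the empty set, and also each $Z$ for which these approximations prove $\delta_Z<\delta_T$. This computable sequence has union $\Exc(\psi)$.
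\end{proof}

\subsection{Realizing an enumerable set}
A machine tests one polynomial at a time and has affine parameters. An auxiliary variable $\xi$ will let us treat subsets of any codimension in any quasiprojective base.

\begin{thmC}
A set $\Sigma\subset T(\C)$ is the exceptional set of a family defined over $\Q$ if and only if it is enumerable. In that case the family can be chosen to consist of birational selfmaps of $\P^9$, with $\delta(\psi_z)$ equal to a fixed integer for $z\notin\Sigma$ and transcendental for $z\in\Sigma$.
\end{thmC}

\begin{proof}
By Proposition~\ref{prop:necessary}, it remains to realize an enumerable set $\Sigma=\bigcup_nZ_n(\C)$. For each $n$, we can compute finitely many integer forms $F_{n,0},F_{n,1},\dots$ of a common degree which cut out $Z_n$ in $T$. Apply Lemma~\ref{lem:program} with $e=2$, with the $m=l+2$ parameters $s_0,\dots,s_l,\xi$, and with
\[
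g_n=\prod_{i=1}^n\ \sum_{d}\xi^dF_{i,d}(s_0,\dots,s_l).
\]
For $z=[z_0:\cdots:z_l]\in T(\C)$, the polynomial $\ell_z=\sum_iz_i\xi^i\in\C[\xi]$ is nonzero. Put
\[
\sigma(z)=(z_0/\ell_z,\dots,z_l/\ell_z,\ \xi)\in\C(\xi)^{l+2}.
\]
This tuple does not depend on the choice of homogeneous coordinates of $z$. Since $\xi$ is transcendental over $\C$, we have $g_n(\sigma(z))=0$ if and only if $z\in Z_1\cup\dots\cup Z_n$.

Define a birational selfmap of $\A^1\times\A^8\subset\P^9$ by
\[
\psi_z(\xi,x)=\bigl(\xi,\varphi_{\sigma(z)}(x)\bigr).
\]
By \eqref{eq:map}, its coordinates have the common denominator
\[
\ell_z\,t^2u^3\,(t^2q^L+t+\omega^2)^3,
\]
which is a nonzero polynomial in $(\xi,x)$ for every $z$. On each chart $z_i=1$, the numerators and this denominator are polynomials in $(z,\xi,x)$ with rational coefficients. So the maps $\psi_z$ form a family over $T$.

By Lemma~\ref{lem:total} and Theorem~\ref{thm:formula}(1), $\delta(\psi_z)=\Delta(J(\sigma(z)))$. If $z\notin\Sigma$, then $J(\sigma(z))$ is empty and $\delta(\psi_z)=D$. This applies in particular to complex points lying over the generic point $\eta$, so $\delta(\psi_\eta)=D$. If $z\in\Sigma$, let $i$ be the least index with $z\in Z_i(\C)$. Then $J(\sigma(z))=\{j_i,j_{i+1},\dots\}$. Hence $\delta(\psi_z)$ is smaller than $D$ by \eqref{eq:drop}, and is transcendental by Lemma~\ref{lem:independent}.
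\end{proof}

\begin{ex}
Each of the following subsets of $\A^1(\C)$ is an exceptional set: the prime numbers, the rational numbers, the algebraic integers, and the algebraic numbers which are not roots of unity.
\end{ex}

\begin{ex}
Let $T=\A^m$, and let $Z_n$ run through all hypersurfaces defined over $\Q$. We obtain a birational selfmap of $\P^9$ over $\Q(s_1,\dots,s_m)$ whose dynamical degree decreases whenever $s_1,\dots,s_m$ are specialized to algebraically dependent values. Thus one cannot in general lower the transcendence degree of a field of definition by specialization, even by one, and keep the dynamical degree.
\end{ex}

\end{document}
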